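# A small finite-dimensional common noise makes non-monotone mean field games well posed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a smooth second-order mean field game on the $d$-dimensional torus. The costs may depend on the whole law of the state and on the mean control. We prove that a common noise of arbitrarily small amplitude, driven by finitely many Brownian motions along trigonometric vector fields, makes the game well posed on any given horizon. No monotonicity, convexity in the state, potential structure or linear-quadratic structure is assumed. The master equation has a unique classical solution, and the equilibrium is unique even among weak equilibria. For large $N$, the $N$-player game has a unique closed-loop Nash equilibrium, whose values and feedbacks converge uniformly at rate $1/N$.

## 1. Introduction

Li, Mou, Wu and Zhou [1] show that common noise can replace monotonicity in a class of linear-quadratic mean field games of controls. Their master equation reduces to a finite-dimensional PDE. They prove convergence of open-loop Nash equilibria and leave closed-loop equilibria open. The general question behind their work is:

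> Can common noise replace monotonicity when the master equation is infinite-dimensional?

### Previous results

The best results I know are the following. References are quoted from memory.

* **With monotonicity.** Global classical solutions and convergence rates are known under Lasry–Lions monotonicity [2]. There are related theories under displacement monotonicity and anti-monotonicity, including results for games of controls [3].
* **Finite-dimensional master equations.** Common noise restores uniqueness in linear-quadratic games [1, 4]. It also does so in finite-state games with Wright–Fisher noise, where $N$-player convergence is known [5].
* **Infinite-dimensional master equations.** Delarue [6] restores uniqueness using an infinite-dimensional Ornstein–Uhlenbeck forcing of a parametrization of the population. This introduces an extra local interaction between players. Delarue and Ouknine [7] use the rearranged stochastic heat equation, an infinite-dimensional reflected dynamics specific to dimension one.
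* **Without uniqueness.** Closed-loop equilibria converge along subsequences to weak equilibria, without rates [8].

### What is new

We answer the question positively in every dimension. The noise is an ordinary term $\sum_k\sigma_k(X_t)\,dW^k_t$ in each player's equation, with no reflection, reweighting or added interaction. The sum can be finite and arbitrarily small. To my knowledge, restoration of uniqueness for general non-monotone games was not known for such a noise, even with infinitely many terms. The same applies to classical solvability of the master equation and to the closed-loop convergence rate.

The state space here is the torus, so the unbounded model of [1] is not literally a special case. We need nondegenerate idiosyncratic noise and smooth nonlocal couplings. The number of Brownian motions depends on the game and on the amplitude. We make no claim about the vanishing-noise limit.

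### Method and credit

If the optimal feedback is a bounded combination of the $\sigma_k$, Girsanov's theorem removes it from the equation of the population. The forward–backward system then decouples. This idea appears in [4] for linear-quadratic games and in Marx's work on McKean–Vlasov equations [9]. It is related to the structure condition of Fuhrman and Tessitore [10].

For a general game the idea looks circular. A noise with Cameron–Martin space $H^s$ absorbs the feedback if the value function lies in $H^{s+1}$, but the noise itself has fewer than $s-d/2$ derivatives. Lemma 1 shows that the energy estimate nevertheless closes in $H^{s+1}$.

That estimate is uniform under Fourier truncation of the noise. The unforced high modes therefore create only a weak forward–backward coupling. This splitting of modes is borrowed from the ergodic theory of the stochastic Navier–Stokes equations [11]. Using the master field as an approximate solution of the Nash system is due to [2].

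## 2. Setting and theorem

Fix $d\ge1$, $T>0$, $\nu>0$ and an integer $s>d/2+4$. Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalized Lebesgue measure and Sobolev spaces $H^\tau$. Put $E=H^{1-s}$. Then $H^s\subset C^4$, the map $y\mapsto\delta_y\in E$ is $C^3$, and the set $\mathcal P$ of probability measures is compact in $E$.

States are lifted to $\mathbb R^d$ when we subtract them. The notation $C_b^\infty$ means Fréchet smooth, with the map and each of its derivatives bounded.

### The noise

Fix numbers $q_n=q_{-n}$, $n\in\mathbb Z^d$, such that
$$c_1(1+|n|^2)^{-s}\le q_n\le c_2(1+|n|^2)^{-s}.\tag{1}$$
The constants $0<c_1\le c_2$ are arbitrary. In particular, they may be as small as we like.

Let $(e_k)$ be the orthonormal basis of $L^2(\mathbb T^d;\mathbb R^d)$ consisting of coordinate vectors times $1$, $\sqrt2\cos(n\cdot x)$ or $\sqrt2\sin(n\cdot x)$. Given $0\le K\le\infty$, keep those $e_k$ whose frequency satisfies $|n|\le K$, and set $\sigma_k=\sqrt{q_n}\,e_k$. With $q(x)=\sum_{|n|\le K}q_ne^{in\cdot x}$,
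$$\sum_k\sigma_k(x)\otimes\sigma_k(y)=q(x-y)I,\qquad \sum_k\partial_j\sigma_k\otimes\sigma_k=0,\qquad \sum_k\|\sigma_k\|_{C^4}^2\le Cc_2.\tag{2}$$
A player's state follows
$$dX_t=\alpha_t\,dt+\sqrt{2\nu}\,dB_t+\sum_k\sigma_k(X_t)\,dW_t^k.\tag{3}$$

### The costs

The costs are $L(x,\alpha,m,\zeta)$ and $G(x,m)$, where $m\in E$ and $\alpha,\zeta\in\mathbb R^d$. The variable $\zeta$ is the mean control. We assume:

* **(A1)** $G\in C_b^\infty$. The function $L$ is smooth, and $L$ and each of its derivatives are bounded on every set $\{|\alpha|\le R\}$.
* **(A2)** $D_\alpha L$ is globally Lipschitz, and $D^2_{\alpha\alpha}L\ge c_0I$ for some $c_0>0$.
* **(A3)** In operator norm, $|(D^2_{\alpha\alpha}L)^{-1}D^2_{\alpha\zeta}L|\le\gamma<1$.

For example, one may take $L=\frac12|\alpha-\varphi(x,m,\zeta)|^2+F(x,m,\zeta)$ with $\varphi,F\in C_b^\infty$ and $|D_\zeta\varphi|\le\gamma$. Any smooth function of $x$ and of integrals $\int\psi_j(x,y)\,m(dy)$ against finitely many smooth kernels is allowed, after a cutoff away from $\mathcal P$.

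Assumption (A3) is void when there is no interaction through controls. It is the analogue of Assumption (B′) in [1]. Some such static condition is necessary: if $L=\frac12|\alpha-\varphi(\zeta)|^2$ and $G=0$, every fixed point of $\varphi$ is an equilibrium, whatever the noise.

Put
$$H(x,p,m,\zeta)=\min_\alpha\{L(x,\alpha,m,\zeta)+p\cdot\alpha\},$$
and let $\hat\alpha(x,p,m,\zeta)$ be the minimizer. Both are smooth, and they and their derivatives are bounded for bounded $p$. Moreover $D_pH=\hat\alpha$ and $|D_xH|\le C(1+|p|)$. The map $\hat\alpha$ is globally Lipschitz, and it is $\gamma$-Lipschitz in $\zeta$.

### Equilibria

A *set-up* for $(t_0,m_0)\in[0,T]\times\mathcal P$ consists of a filtration $(\mathcal F_t)$, independent $(\mathcal F_t)$-Brownian motions $B,W^k$ started at $t_0$, an $\mathcal F_{t_0}$-measurable $\xi\sim m_0$, and a subfiltration $(\mathcal G_t)$ such that:

* $W$ is $(\mathcal G_t)$-adapted;
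* $(\xi,B)$ is independent of $\mathcal G_T$;
* $\mathcal F_t$ and $\mathcal G_T$ are conditionally independent given $\mathcal G_t$.

Controls are square-integrable $(\mathcal F_t)$-progressive processes. Given a control $\alpha$, with state $X$ started at $\xi$, put $m_t=\operatorname{Law}(X_t\mid\mathcal G_t)$ and $\zeta_t=\mathbb E[\alpha_t\mid\mathcal G_t]$. We call $\alpha$ an *equilibrium* if it minimizes
$$\alpha'\longmapsto\mathbb E\Big[\int_{t_0}^TL(X^{\alpha'}_t,\alpha'_t,m_t,\zeta_t)\,dt+G(X_T^{\alpha'},m_T)\Big].$$
Since $(\mathcal G_t)$ may be larger than the filtration of $W$, weak equilibria are included.

### The master equation

Put $a=\nu+q(0)/2$ and $\Sigma_km=-\operatorname{div}(\sigma_km)$. Write $\partial_m$ for the Fréchet derivative in $E$. The Lions derivatives are
$$D_mU(y)=D_y\,\partial_mU[\delta_y],\qquad D^2_{mm}U(y,y')=D_yD_{y'}\,\partial_m^2U[\delta_y,\delta_{y'}].$$
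For $m\in\mathcal P$, define
$$
\begin{aligned}
\mathcal LU&=a\Delta_xU+\partial_mU[a\Delta m]+\sum_k\sigma_k(x)\cdot D_x\partial_mU[\Sigma_km]+\tfrac12\sum_k\partial_m^2U[\Sigma_km,\Sigma_km]\\
&=a\Delta_xU+\int\big(a\operatorname{div}_y+q(x-y)\operatorname{div}_x\big)D_mU\,m(dy)+\tfrac12\iint q(y-y')\operatorname{tr}D^2_{mm}U\,m(dy)m(dy').
\end{aligned}
$$
Given $U$, assumption (A3) shows that there is a unique pair $(b,Z)$ with
$$b(t,x,m)=\hat\alpha\big(x,D_xU(t,x,m),m,Z(t,m)\big),\qquad Z(t,m)=\int b(t,y,m)\,m(dy).\tag{4}$$
The master equation on $[0,T]\times\mathbb T^d\times\mathcal P$ is
$$\partial_tU+\mathcal LU+H(x,D_xU,m,Z)+\int b(t,y,m)\cdot D_mU(y)\,m(dy)=0,\qquad U(T)=G.\tag{5}$$

We call $U$ *regular* if it has an extension to $m\in E$ such that:

* $m\mapsto U(t,\cdot,m)$ belongs to $C_b^\infty(E;H^{s+1})$, with bounds uniform in $t$;
* each $\partial_m^nU(t,\cdot,m)[h_1,\dots,h_n]$, $n\ge0$, is continuous in $t$ with values in $H^s$;
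* $\partial_tU$ and $\partial_tD_xU$ exist and are continuous on $[0,T]\times\mathbb T^d\times\mathcal P$.

### The $N$-player game

Let $\mathbf X=(X^1,\dots,X^N)$ solve (3) with zero drift, independent noises $B^i$, the same $W$, and i.i.d. initial positions of law $m_0$ at time $0$. A *closed-loop strategy* is a bounded progressive functional of the paths of $(\mathbf X,W)$. No common bound on strategies is imposed.

A profile $\boldsymbol\alpha$ defines a probability $\mathbb P^{\boldsymbol\alpha}$ by Girsanov's theorem. Under it, $W$ and $B^{\boldsymbol\alpha,i}=B^i-(2\nu)^{-1/2}\int\alpha^i\,dt$ are independent Brownian motions, so $X^i$ solves (3) with drift $\alpha^i$. Player $i$ minimizes
$$\mathbb E^{\boldsymbol\alpha}\Big[\int_0^TL(X^i_t,\alpha_t^i,m_t^N,\bar\alpha_t^{-i})\,dt+G(X_T^i,m_T^N)\Big],$$
where $m^N=\frac1N\sum_j\delta_{X^j}$ and $\bar\alpha^{-i}=\frac1{N-1}\sum_{j\ne i}\alpha^j$.

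> **Theorem.** Assume (1) and (A1)–(A3). There is $K_0<\infty$ such that the following hold for every $K_0\le K\le\infty$.
>
> **(i)** The master equation (5) has exactly one regular solution $U$.
>
> **(ii)** For every $(t_0,m_0)$ and every set-up, there is exactly one equilibrium. It is $\alpha_t=b(t,X_t,m_t)$. Its flow $m$ is adapted to $W$, and its law does not depend on the set-up.
>
> **(iii)** There are $N_0$ and $C$ such that, for $N\ge N_0$, the $N$-player game has exactly one closed-loop Nash equilibrium. It is Markovian. Its values $V^i$ and feedbacks $\alpha^{*i}$ satisfy, for all $i,t,\mathbf x$,
> $$|V^i(t,\mathbf x)-U(t,x^i,m^N_{\mathbf x})|+|\alpha^{*i}(t,\mathbf x)-b(t,x^i,m^N_{\mathbf x})|\le \frac CN.$$
> If $\bar X^i$ is the mean field equilibrium state with the same initial position and noises as player $i$, then
> $$\mathbb E\sup_t|X_t^i-\bar X_t^i|^2+\sup_t\mathbb E\|m_t^N-m_t\|_E^2\le \frac CN.$$

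Uniqueness of controls is up to null sets. For $K=\infty$, one fixed noise works for all games satisfying (A1)–(A3) and all horizons.

**The usual additive noise, $K=0$, does not suffice.** Take $d=1$, $L=\alpha^2/2$, $G=-\Lambda\int\cos(x-y)\,m(dy)$, and $m_0$ uniform. The common noise disappears in the frame $X-\sqrt{q_0}\,W$. By the Hopf–Cole formula, the best response to the terminal cost $-c\cos x$ has the even terminal density
$$\psi\; e^{\nu T\Delta}\big(1/e^{\nu T\Delta}\psi\big),\qquad \psi=e^{c\cos x/(2\nu)}.$$
Its cosine moment $\varphi(c)$ is smooth and bounded, with $\varphi(0)=0$ and $\varphi'(0)=(1-e^{-2\nu T})/(4\nu)$. If $\Lambda\varphi'(0)>1$, the equilibrium condition $c=\Lambda\varphi(c)$ has a positive root. Translations then give a continuum of equilibria.

### Standard tools

We use the variational theory of linear stochastic evolution equations, including Itô's formula for the squared norm [12], and Hilbert-space stochastic calculus [13]. We also use the following Sobolev facts [14], for integer $\tau$.

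* **(S1)** If $\tau>d/2$, then $H^\tau$ is an algebra. Let $\Phi(x,w,\pi)$ be smooth, with $\pi$ a Hilbert-space parameter, and let $\Phi$ and its derivatives be bounded for bounded $w$. Then $(w,\pi)\mapsto\Phi(\cdot,w(\cdot),\pi)\in H^\tau$ is smooth, with derivatives bounded for bounded $\|w\|_\tau$, and
$$\|\Phi(\cdot,w,\pi)\|_\tau\le C(\|w\|_\infty)(1+\|w\|_\tau).$$
* **(S2)** If $\tau>d/2+1$, then $|\langle\varphi,c\cdot D\varphi\rangle_\tau|\le C\|c\|_\tau\|\varphi\|_\tau^2$ for vector fields $c$.

## 3. The key estimate

In Sections 3–5, **constants do not depend on $K$**. We use the equivalent norms
$$\|\varphi\|_\tau^2=\sum_nw_n^{2\tau}|\hat\varphi(n)|^2,\qquad w_n=(\lambda^2+|n|^2)^{1/2},$$
where $\lambda\ge1$ is chosen in Lemma 1. An unmarked norm is that of $H^{s+1}$ or $\ell^2(H^{s+1})$. For $v=(v^k)\in\ell^2(H^{s+1})$ and $\theta\in\ell^2$, put
$$\Gamma v=\sum_k\sigma_k\cdot Dv^k,\qquad v\theta=\sum_kv^k\theta^k.$$

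**Lemma 1.** For $\lambda$ large enough, every $K$, and $\tau\in\{s-2,s\}$,
$$\sum_k\|\Sigma_k\mu\|_{-\tau-1}^2\le(2a-\nu)\|\mu\|_{-\tau}^2.$$
Consequently $\|\Gamma v\|_s^2\le(2a-\nu)\|v\|^2$.

*Proof.* By density we may take $\mu$ smooth. The first identity in (2) gives
$$\sum_k|\widehat{\Sigma_k\mu}(n)|^2=|n|^2\sum_{|l|\le K}q_l|\hat\mu(n-l)|^2.$$
So the left side of the claim is at most $\sum_j|\hat\mu(j)|^2\sum_{|l|\le K}q_lw_{j+l}^{-2\tau}$.

Since $w_j\le w_{j+l}+|l|$, we have $w_j^{2\tau}\le(1+\varepsilon)w_{j+l}^{2\tau}+C_\varepsilon|l|^{2\tau}$, with $C_\varepsilon$ independent of $\lambda$. Since $\tau\le s$, we also have $q_l|l|^{2\tau}\le c_2$. Therefore
$$w_j^{2\tau}\sum_{|l|\le K}q_lw_{j+l}^{-2\tau}\le(1+\varepsilon)q(0)+C_\varepsilon c_2\sum_nw_n^{-2\tau}.$$
Choose $\varepsilon$ with $\varepsilon\sum_{n\in\mathbb Z^d}q_n\le\nu/2$. The last sum above tends to $0$ as $\lambda\to\infty$, because $\tau>d/2$. For large $\lambda$ the right side is thus at most $q(0)+\nu=2a-\nu$.

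The bound on $\Gamma$ follows from the case $\tau=s$ and the duality $\int\mu\,\Gamma v=\sum_k\int(\Sigma_k\mu)\,v^k$. ∎

Fix such a $\lambda$. We work in the Gelfand triples
$$H^{s+2}\subset H^{s+1}\subset H^s,\qquad H^{2-s}\subset E\subset H^{-s}.$$
The quadratic form $2aX^2-2\sqrt{2a-\nu}\,XY+Y^2$ is positive definite, uniformly in $K$. Hence Lemma 1 gives, for some $c>0$,
$$2\langle y,a\Delta y+\Gamma z\rangle_{s+1}-\|z\|^2\le-c\big(\|y\|_{s+2}^2+\|z\|^2\big)+C\|y\|^2.\tag{6}$$
It also gives
$$2\langle\mu,a\Delta\mu\rangle_E+\sum_k\|\Sigma_k\mu\|_E^2\le-\nu\|\mu\|_{2-s}^2+C\|\mu\|_E^2.\tag{7}$$

Let $\beta=(\beta^k)$ be independent Brownian motions, with augmented filtration $(\mathcal F_r)$ and conditional expectations $\mathbb E_r$. On $[t,T]$ consider the linear equations
$$d\mu=(a\Delta\mu+\phi)\,dr+\sum_k\Sigma_k\mu\,d\beta^k,\tag{8}$$
$$-dy=(a\Delta y+\Gamma z+z\theta+\phi)\,dr-z\,d\beta.\tag{9}$$
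Here $\theta$ is bounded and progressive. The source $\phi$ is progressive and square integrable in $H^{-s}$ for (8), and in $H^s$ for (9).

Both equations are uniquely solvable for square-integrable data $\mu_t\in E$, respectively $y_T\in H^{s+1}$. Solutions are continuous in the middle space of the triple and square integrable in the smallest one, and $z$ is square integrable. For (8), this is the variational theorem, by (7). For (9) with $\Gamma=0$ and $\theta=0$, solve each Fourier mode by martingale representation. Then apply the method of continuity to $(\epsilon\Gamma,\epsilon\theta)$, $0\le\epsilon\le1$, for which (6) gives a uniform energy estimate.

For processes on $[t,T]$, write $y^*$ for the supremum of the norm and $[z]=(\int_t^T\|z\|^2dr)^{1/2}$. Write $|\cdot|_p$ for the $L^p(\Omega)$ norm.

**Lemma 2.** Suppose $\mu$ solves (8) and $\|\phi_r\|_{-s}\le C_0\|\mu_r\|_E+S$ for a random variable $S\ge0$. Then, for $p\ge4$,
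$$|\mu^*|_p\le C_{p,C_0}\big(|\mu_t|_p+|S|_p\big).$$

*Proof.* Let $\varphi=(\lambda^2-\Delta)^{1-s}\mu$. For $\theta\in\ell^2$, let $c=\sum_k\theta^k\sigma_k$, so that $\|c\|_s\le C|\theta|$ by (1). By (S2),
$$\Big|\sum_k\theta^k\langle\mu,\Sigma_k\mu\rangle_E\Big|=|\langle\varphi,c\cdot D\varphi\rangle_{s-1}|\le C|\theta|\,\|\mu\|_E^2.$$
Thus $\sum_k\langle\mu,\Sigma_k\mu\rangle_E^2\le C\|\mu\|_E^4$. Itô's formula and (7) now give
$$d\|\mu\|_E^2\le C(\|\mu\|_E^2+S^2)\,dr+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C\|\mu\|_E^4\,dr.$$
Localization, the Burkholder–Davis–Gundy (BDG) inequality and Gronwall's lemma finish the proof. ∎

## 4. A weakly coupled forward–backward system

Let $f,\theta,\rho$ be $C_b^\infty$ maps from $H^{s+1}\times E$ to $H^s$, $\ell^2$ and $H^{-s}$ respectively. Let $g\in C_b^\infty(E;H^{s+1})$. Let $M$ bound the suprema and Lipschitz constants of $f,\theta,g$, and let $\kappa$ be the Lipschitz constant of $\rho$. We study
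$$dm=\big(a\Delta m+\rho(u,m)\big)dr+\sum_k\Sigma_km\,d\beta^k,\tag{10}$$
$$-du=\big(a\Delta u+\Gamma v+f(u,m)+v\,\theta(u,m)\big)dr-v\,d\beta,\qquad u_T=g(m_T).\tag{11}$$
No smallness of $M$ or $T$ is required.

**Lemma 3.** For every continuous adapted $E$-valued process $m$, equation (11) has a unique solution. It satisfies
$$\|u_r\|^2+\mathbb E_r\int_r^T\big(\|u\|_{s+2}^2+\|v\|^2\big)\le C_M.\tag{12}$$

*Proof.* Freeze an input $\bar u$ in $f$ and $\theta$, and solve the resulting equation (9). Itô's formula for $e^{Cr}\|u_r\|^2$, together with (6), gives (12) for every input.

Take two bounded inputs with difference $\bar y$. Let $(y,z)=(u-u',v-v')$ be the difference of the outputs. Since $v\theta-v'\theta'=z\theta+v'(\theta-\theta')$, the same calculation gives
$$\|y_r\|^2\le C\,\mathbb E_r\int_r^T\big(\|\bar y\|^2+\|v'\|\,\|y\|\,\|\bar y\|\big).$$
Let $D(r)$ and $\bar D(r)$ be the essential suprema of $\|y\|$ and $\|\bar y\|$ on $[r,T]\times\Omega$. By (12) and Cauchy–Schwarz,
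$$D(r)^2\le C\int_r^T\bar D^2+C\,D(r)\Big(\int_r^T\bar D^2\Big)^{1/2}.$$
Hence $D(r)^2\le C\int_r^T\bar D^2$. So an iterate of the solution map is a contraction on bounded continuous adapted processes. ∎

We will use Khasminskii's inequality. If $\ell\ge0$ is adapted and $\mathbb E_r\int_r^{r_1}\ell\le\varepsilon$ for all $r\in[r_0,r_1]$, then successive conditioning gives $\mathbb E_{r_0}(\int_{r_0}^{r_1}\ell)^n\le n!\,\varepsilon^n$.

In particular, $[v]$ has all moments. Moreover, (12) gives $\mathbb E_r\int_r^{r+\delta}\|v\|\le C\sqrt\delta$. Splitting $[r,T]$ into short intervals yields
$$\mathbb E_r\exp\Big(\Lambda\int_r^T\|v\|\Big)\le C_{M,\Lambda}\qquad\text{for every }\Lambda>0.\tag{13}$$

**Lemma 4.** Let $(y,z)$ be a finite linear combination of solutions of (11), with bounded $\mathcal F_t$-measurable coefficients. Suppose
$$-dy=(a\Delta y+\Gamma z+\phi+\psi)\,dr-z\,d\beta.$$
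Suppose also that, for some $v$ satisfying (12), a process $\eta\ge0$ and a random variable $S$,
$$\|y_T\|\le S,\qquad \|\phi\|_s\le M\|y\|+S,\qquad \|\psi\|\le M\|z\|+\|v\|(M\|y\|+S)+\eta,\qquad [\eta]\le S.$$
Then, for $p>4$,
$$|y^*|_p\le C_{p,M}|S|_p,\qquad |[z]|_p\le C_{p,M}|S|_{2p}.$$

*Proof.* The process $y$ is bounded and $[z]$ has all moments. Put $\ell=C(1+\|v\|)$. By (6) and Young's inequality,
$$-d\|y\|^2+\tfrac c2\|z\|^2dr\le\big(\ell\,(\|y\|^2+S^2)+\eta^2\big)dr-2\langle y,z\,d\beta\rangle.\tag{14}$$
Multiply by $\exp\int_r^{\cdot}\ell$, integrate, and condition on $\mathcal F_r$. Using (13),
$$\|y_r\|^2\le3\,\mathbb E_r\big[e^{\int_r^T\ell}S^2\big]\le C(\mathbb E_rS^4)^{1/2}.$$
Doob's inequality gives the first estimate. Integrating (14) without a weight and applying BDG gives
$$|[z]|_p^2\le C\Big|\big((y^*)^2+S^2\big)\Big(1+\int\ell\Big)\Big|_{p/2}+C|y^*|_p\,|[z]|_p.$$
Hölder's inequality and (13) give the second estimate. ∎

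**Proposition 5.** There is $\kappa_0=\kappa_0(M)>0$ with the following property. If $\kappa\le\kappa_0$, then (10)–(11) has a unique solution for every initial condition $m_t\in L^8(\mathcal F_t;E)$. There is a deterministic map $U$ such that $u_r=U(r,m_r)$ for all these solutions. Moreover $U(t,\cdot)\in C_b^\infty(E;H^{s+1})$, with bounds uniform in $t$.

*Proof.* **Step 1: existence.** Let $C_F$ be the constant of Lemma 2 for $p=8$ and $C_0=0$. Let $C_B$ be the constant of Lemma 4 for $p=8$. Choose $\kappa_0$ so that
$$C_F\,\kappa_0\,(1+MC_B)\le\tfrac12.\tag{15}$$
Given a process $m$, solve (11), and then solve (8) with source $\rho(u,m)$. For two inputs $m,m'$, Lemma 4 applies with $S=M(m-m')^*$ and $\eta=0$. By (15), the resulting map is a contraction for the norm $|m^*|_8$. The same estimates show that $m$ and $u$ are Lipschitz in the initial condition in $L^8$.

For a deterministic initial condition $m^0$, the system can be solved in the filtration of the increments of $\beta$ after $t$. Hence $U(t,m^0):=u_t$ is deterministic. The identity $u_t=U(t,m_t)$ holds for simple initial conditions by uniqueness, and for all initial conditions by continuity. Restricting a solution to $[r,T]$ gives $u_r=U(r,m_r)$.

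**Step 2: finite differences.** Let $\mathsf d_h\Psi(m^0)=\Psi(m^0+h)-\Psi(m^0)$. Given $h_1,h_2,\ldots\in E$, write $\mathsf d_I=\prod_{i\in I}\mathsf d_{h_i}$. We claim that for every finite nonempty $I$ and every $p<\infty$,
$$\big|(\mathsf d_Im)^*+(\mathsf d_Iu)^*+[\mathsf d_Iv]\big|_p\le C_{p,|I|}\prod_{i\in I}\|h_i\|_E,\tag{16}$$
uniformly in $(t,m^0)$. We use induction on $|I|$ and put $(\mu,y,z)=\mathsf d_I(m,u,v)$.

For each $\Phi\in\{f,\theta,\rho,g\}$, in the norm of its target space,
$$\|\mathsf d_I\Phi(u,m)\|\le\operatorname{Lip}(\Phi)\big(\|y\|+\|\mu\|_E\big)+S_0.\tag{17}$$
Here $S_0$ is a constant times a finite sum of products $\prod_{J\in\pi}\big((\mathsf d_Ju)^*+(\mathsf d_Jm)^*\big)$. The index $\pi$ runs over partitions of $I$ into at least two blocks, and the factors are evaluated at shifted initial conditions.

To prove (17), interpolate the $2^{|I|}$ values of $(u,m)$ by a multi-affine function on $[0,1]^I$. Then $\mathsf d_I\Phi$ is the integral over this cube of the full mixed derivative of the composition. Apply the chain rule. Each mixed derivative of the interpolant is a convex combination of shifted finite differences, and the one-block partition gives the first term of (17).

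The discrete Leibniz rule is
$$\mathsf d_I(v\theta)(m^0)=\sum_{J\subset I}\mathsf d_Jv(m^0)\;\mathsf d_{I\setminus J}\theta\Big(m^0+\sum_{j\in J}h_j\Big).$$
The term $J=I$ is bounded by $M\|z\|$. The term $J=\emptyset$ is bounded by $\|v\|$ times the right side of (17). Let $\eta$ be the sum of the norms of the other terms, and put $S_1=S_0+[\eta]$. By induction and Hölder's inequality,
$$|S_1|_p\le C\prod_{i\in I}\|h_i\|_E\quad\text{for all }p.$$
If $|I|=1$, then $S_1=0$.

Apply Lemma 4 with $S=M\mu^*+S_1$, and Lemma 2 with $S=\kappa(y^*+\mu^*)+S_1$. By (15),
$$|y^*|_8+|\mu^*|_8\le C\big(|\mu_t|_8+|S_1|_8\big).$$
The same argument applies on $[r,T]$ after multiplication by the indicator of any event in $\mathcal F_r$. Therefore
$$\|y_r\|\le C\|\mu_r\|_E+CS_2,\qquad S_2:=\sup_r(\mathbb E_rS_1^8)^{1/8}.$$
It follows that $\|\mathsf d_I\rho\|_{-s}\le C\|\mu\|_E+CS_2$. For every $p>8$, Lemma 2 and Doob's inequality now give
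$$|\mu^*|_p\le C_p\big(|\mu_t|_p+|S_1|_p\big).$$
Finally, $\mu_t=h_i$ if $I=\{i\}$, and $\mu_t=0$ otherwise. Lemma 4 bounds $y^*$ and $[z]$, which proves (16).

**Step 3: smoothness.** By (16), $\Psi=U(t,\cdot)$ satisfies $\|\mathsf d_I\Psi\|\le C_{|I|}\prod_{i\in I}\|h_i\|_E$ for all $I$. Any bounded Banach-valued map with these bounds is $C_b^\infty$, as follows.

Since $\mathsf d_{2h}-2\mathsf d_h=\mathsf d_h^2$, the quotients $2^j\mathsf d_{2^{-j}h}\Psi$ converge. Their limit differs from $\mathsf d_h\Psi$ by at most $C_2\|h\|_E^2$ and is bounded by $C_1\|h\|_E$. It is additive in $h$, because $\mathsf d_{h+h'}-\mathsf d_h-\mathsf d_{h'}=\mathsf d_h\mathsf d_{h'}$. It is therefore the Fréchet derivative of $\Psi$. This derivative satisfies the same bounds with $C_{n+1}$ in place of $C_n$, so the argument can be iterated. ∎

## 5. Solving the master equation

### Step 1: the coefficients

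Fix $R>0$. Let $\chi_1(u)\in[0,1]$ be a smooth function of $\|u\|^2$, equal to $1$ for $\|u\|\le R$ and to $0$ for $\|u\|\ge R+1$.

Let $\chi_2\in C_b^\infty(E;[0,1])$ equal $1$ on $\mathcal P$ and vanish outside its $\varepsilon$-neighbourhood. Such a function is obtained by covering the compact set $\mathcal P$ with finitely many balls. Consider the equation
$$\zeta=\chi_1(u)\chi_2(m)\,\big\langle m,\hat\alpha(\cdot,Du,m,\zeta)\big\rangle,$$
where the bracket is the pairing of a distribution with a function. By (S1), the right side is $C_b^\infty$ in $(u,m,\zeta)$. Its Lipschitz constant in $\zeta$ is at most $\gamma+C_R\varepsilon$, which is less than $1$ for small $\varepsilon$. So the equation defines a map $\zeta(u,m)\in C_b^\infty$.

Let $\Pi_K$ be the projection onto frequencies $|n|\le K$. Define
$$f=\chi_1(u)\,H(\cdot,Du,m,\zeta(u,m)),\qquad \mathsf b=\chi_1(u)\,\hat\alpha(\cdot,Du,m,\zeta(u,m)),\qquad g(m)=G(\cdot,m).$$
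Define $\theta$ and $\rho$ by
$$\sum_k\theta^k\sigma_k=\Pi_K\mathsf b,\qquad \rho=-\chi_2(m)\operatorname{div}\big(m\,(1-\Pi_K)\mathsf b\big).$$

By (S1), $f$ and $\mathsf b$ are $C_b^\infty$ with values in $H^s$. The lower bound in (1) makes $\mathsf b\mapsto\theta$ bounded from $H^s$ to $\ell^2$, uniformly in $K$. Hence $M$ can be chosen depending on $R$ but not on $K$. Moreover,
$$\|\operatorname{div}(mc)\|_{-s}\le C\|m\|_E\|c\|_{s-1},\qquad \|(1-\Pi_K)c\|_{s-1}\le K^{-1}\|c\|_s.$$
Thus $\rho\in C_b^\infty$ and
$$\kappa\le C_R/K.\tag{18}$$

### Step 2: an a priori bound

We show that every solution of (11) satisfies $\|u_r\|\le R_0$, where $R_0$ is **independent of $R$, $K$ and the process $m$**.

Since $\theta$ is bounded, $W=\beta-\int\theta\,dr$ is a Brownian family under an equivalent probability. Under this probability,
$$-du=(a\Delta u+\Gamma v+f)\,dr-v\,dW.\tag{19}$$
Add an independent Brownian motion $B$. Let $X$ solve (3) from an arbitrary time and point, with drift $\mathsf b(u_r,m_r)(X_r)$. Put
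$$P_r=Du_r(X_r),\qquad Q_r^k=(Dv_r^k+D^2u_r\,\sigma_k)(X_r).$$

Apply the Itô–Wentzell formula. Here it is simply Itô's formula for the evaluation map on $H^{s-1}\times\mathbb R^d$, which is valid because $H^{s-1}\subset C^3$. The second-order and transport terms cancel. Using the second identity in (2), we get
$$dP^j=-\Big(\chi_1\,\partial_{x_j}H+\sum_k\partial_j\sigma_k\cdot Q^k\Big)dr+\sum_kQ^{k,j}\,dW^k+\sqrt{2\nu}\,D\partial_ju\cdot dB.$$
The drift is bounded by $C(1+|P|+|Q|)$, with $C$ independent of $R$. So for a large $C'$ independent of $R$, the process $e^{C'r}(1+|P_r|^2)$ is a local submartingale. It is bounded by (12), so it is a submartingale. Its terminal value is controlled by $\|D_xG\|_\infty$. Hence $\|Du_r\|_\infty\le C$, independently of $R$.

Now (S1) gives $\|f\|_s\le C(1+\|u\|)$, independently of $R$. By (19) and (6), $e^{C''r}(1+\|u_r\|^2)$ is also a bounded local submartingale, with $C''$ independent of $R$. This proves the bound.

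Fix $R=R_0$. Then $\chi_1(u_r)=1$ along all solutions. By (18), we may choose a finite $K_0$ such that $\kappa\le\kappa_0(M)$ for all $K\ge K_0$. Let $U(t,x,m)$ be the field given by Proposition 5.

### Step 3: continuity in time

Start (10)–(11) at $(t,m^0)$. Taking expectations in (11) and using (12), we get for $t'>t$
$$\|U(t,m^0)-U(t',m^0)\|_s\le C\sqrt{t'-t}+C\,\mathbb E\|m_{t'}-m^0\|_E.$$
Since $\rho$ is bounded, (7) shows that $m_{t'}$ is within $C\sqrt{t'-t}$ in $L^2$ of the solution of (8) with zero source. That equation is time-homogeneous and has continuous paths. So the right side tends to $0$ with $t'-t$.

Thus $U$ is continuous in $t$ with values in $H^s$. So is each directional derivative in $m$, because it is a limit of difference quotients, uniformly in $t$.

### Step 4: probability measures are preserved

Let $m^0\in\mathcal P$. The adapted vector field $c_r=\chi_2(m_r)(1-\Pi_K)\mathsf b(u_r,m_r)$ is bounded in $H^s$. Solve (3) with drift $c_r(X_r)$, common noise $\beta$, and an independent initial position of law $m^0$.

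The conditional law of $X_r$ given $\beta$ solves (8) with $\phi=-\operatorname{div}(c_r\mu)$. So does $m_r$. By Lemma 2 they coincide.

Hence $m_r\in\mathcal P$, both cutoffs equal $1$, and $\mathsf b(u_r,m_r)=b(r,\cdot,m_r)$ with $b$ as in (4). In particular, $m_r$ is an Itô process in $E$ with bounded coefficients.

### Step 5: identification of $v$

We claim that, for $m^0\in\mathcal P$,
$$v_r^k(x)=\partial_mU(r,x,m_r)[\Sigma_km_r]\quad\text{a.e.}\tag{20}$$
Take a partition $(t_j)$ of mesh $\delta$. Compute $u_{t_{j+1}}(x)-\mathbb E_{t_j}u_{t_{j+1}}(x)$ in two ways: from (11), and from Itô's formula for $U(t_{j+1},x,m_r)$ with the time argument frozen. The two stochastic integrals differ by centred drift integrals. The drifts are square integrable, so Itô's isometry and Cauchy–Schwarz give
$$\sum_j\mathbb E\int_{t_j}^{t_{j+1}}\sum_k\big|v_r^k(x)-\partial_mU(t_{j+1},x,m_r)[\Sigma_km_r]\big|^2dr\le C\delta.$$
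Let $\delta\to0$ and use Step 3.

### Step 6: the equation

By (20), the drift expression in (11), evaluated at $x$, equals $F(r,x,m_r)$, where
$$F=a\Delta_xU+\sum_k\sigma_k\cdot D_x\partial_mU[\Sigma_km]+H(x,D_xU,m,Z)+\partial_mU[-\operatorname{div}(m\,\Pi_Kb)].$$
Take expectations in (11) and apply Itô's formula to $U(t',x,m_r)$. This gives
$$
\begin{aligned}
U(t,x,m^0)-U(t',x,m^0)=\mathbb E\int_t^{t'}\Big(&F(r,x,m_r)+\tfrac12\sum_k\partial_m^2U(t',x,m_r)[\Sigma_km_r,\Sigma_km_r]\\
&+\partial_mU(t',x,m_r)\big[a\Delta m_r-\operatorname{div}\big(m_r(1-\Pi_K)b(r,\cdot,m_r)\big)\big]\Big)dr.
\end{aligned}
$$
By Step 3 and (4), $b(r,\cdot,m)$ is continuous in $(r,m)$ with values in $H^{s-1}$. The integrand is therefore a continuous function on the compact set $[0,T]^2\times\mathbb T^d\times\mathcal P$. Also $\mathbb E\|m_r-m^0\|_E^2\le C(r-t)$.

Divide by $t'-t$ and let it tend to $0$. The terms containing $\Pi_Kb$ and $(1-\Pi_K)b$ add up to $\int b\cdot D_mU\,dm$. Hence $\partial_tU$ exists and (5) holds.

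All the other terms of (5) have jointly continuous $x$-derivatives. So $\partial_tD_xU$ exists and is continuous, and $U$ is a regular solution.

## 6. Uniqueness: proof of (i) and (ii)

In this section $U$ is any regular solution. By (4) and (A3), $b$ is bounded and Lipschitz in $(x,m)$ for the norm of $E$.

Itô's formula holds for $U$ and $D_xU$ along Itô processes $(X_t,m_t)$ with $m_t\in\mathcal P$. Indeed, on each interval of a partition, use Itô's formula with time frozen and the fundamental theorem of calculus with $(x,m)$ frozen. Then refine the partition.

For any control on any set-up, the conditional law of the state satisfies, in $E$,
$$dm_t=\Big(a\Delta m_t+\mathbb E\big[\alpha_t\cdot(D_y\delta_y)|_{y=X_t}\bigm|\mathcal G_t\big]\Big)dt+\sum_k\Sigma_km_t\,dW^k_t.\tag{21}$$
To see this, apply Itô's formula to $\delta_{X_t}$ and condition on $\mathcal G_T$. Conditional independence lets the conditioning pass inside the $dt$ and $dW$ integrals. The $dB$ integral vanishes, because every bounded $(\mathcal G_t)$-martingale is an $(\mathcal F_t)$-martingale independent of $B$, and hence orthogonal to $B$.

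### Existence of an equilibrium

Consider (3) with $\alpha_t=b(t,X_t,\operatorname{Law}(X_t\mid\mathcal G_t))$. We have
$$\|\operatorname{Law}(X\mid\mathcal G_t)-\operatorname{Law}(X'\mid\mathcal G_t)\|_E\le C\,\mathbb E\big[|X-X'|\bigm|\mathcal G_t\big].$$
So Picard iteration gives a unique solution. The iterates are functionals of $(\xi,B,W)$ that do not depend on the set-up. In particular, $m$ is adapted to $W$. By (4), $\zeta_t=Z(t,m_t)$.

For any control $\alpha'$ and any initial point, (5) and (21) show that $U(t,X_t^{\alpha'},m_t)$ has drift
$$\alpha'\cdot D_xU-H(X^{\alpha'},D_xU,m,\zeta)\ \ge\ -L(X^{\alpha'},\alpha',m,\zeta),$$
with equality for the feedback $b$. Thus $\alpha$ is an equilibrium. Moreover, $U(t_0,x,m_0)$ is the optimal cost of a player who starts at $x$ and faces this equilibrium.

### Uniqueness of the equilibrium

Let $\alpha$ be any equilibrium, with associated $X,m,\zeta$. Put
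$$P=-D_\alpha L(X,\alpha,m,\zeta),\quad \bar P=D_xU(t,X,m),\quad \bar\alpha=b(t,X,m),\quad \bar\zeta=Z(t,m).$$
Then $\alpha=\hat\alpha(X,P,m,\zeta)$, $\bar\alpha=\hat\alpha(X,\bar P,m,\bar\zeta)$, and $\zeta_t-\bar\zeta_t=\mathbb E[\alpha_t-\bar\alpha_t\mid\mathcal G_t]$. By (A3),
$$|\zeta_t-\bar\zeta_t|_2\le|\alpha_t-\bar\alpha_t|_2\le C|P_t-\bar P_t|_2.\tag{22}$$

Let $Q^k=D_x^2U\,\sigma_k+D_x\partial_mU[\Sigma_km]$. By (2),
$$\partial_j\mathcal LU-\mathcal L\partial_jU=\sum_k\partial_j\sigma_k\cdot Q^k.$$
Differentiate (5) in $x_j$, and use Itô's formula with (21). This gives
$$d\bar P^j=\Big(-\partial_{x_j}L(X,\alpha,m,\zeta)-\sum_k\partial_j\sigma_k\cdot Q^k+\mathcal R^j\Big)dt+\sum_kQ^{k,j}dW^k+\sqrt{2\nu}\,D_x\partial_jU\cdot dB,\tag{23}$$
where
$$
\begin{aligned}
\mathcal R={}&D_xL(X,\alpha,m,\zeta)-D_xL(X,\bar\alpha,m,\bar\zeta)+D_x^2U\,(\alpha-\bar\alpha)\\
&+\partial_mD_xU\Big[\mathbb E\big[(\alpha-\bar\alpha)\cdot(D_y\delta_y)|_{y=X}\bigm|\mathcal G_t\big]\Big].
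\end{aligned}
$$
In the first difference, replace $\alpha$ by the bounded control $\bar\alpha$ using (A2), and then $\zeta$ by $\bar\zeta$ using (A1). With (22), we obtain
$$|\mathcal R_t|_2\le C|P_t-\bar P_t|_2.$$

Now perturb $\alpha$ in a square-integrable direction $\eta$. The $L^2$ derivative $Y$ of the state solves
$$dY=\eta\,dt+\sum_kD\sigma_k(X)\,Y\,dW^k,\qquad Y_{t_0}=0.$$
Since $|D_xL|+|D_\alpha L|\le C(1+|\alpha|)$, we may differentiate the cost. Optimality gives
$$\mathbb E\Big[\int_{t_0}^T(D_xL\cdot Y-P\cdot\eta)\,dt+\bar P_T\cdot Y_T\Big]=0.$$
Compute $\mathbb E[\bar P_T\cdot Y_T]$ from (23). The terms containing $Q$ cancel, and we are left with
$$\mathbb E\int_{t_0}^T\big((\bar P-P)\cdot\eta+\mathcal R\cdot Y\big)dt=0.\tag{24}$$

Suppose $P=\bar P$ a.e. on $[t_2,T]$, so that $\mathcal R=0$ there. This holds trivially for $t_2=T$. Take $\eta=(\bar P-P)\mathbf 1_{[t_1,t_2]}$ and put $I=\mathbb E\int|\eta|^2dt$. Then $Y=0$ before $t_1$, and $|Y_t|_2\le C\sqrt{(t_2-t_1)I}$. So (24) gives
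$$I\le C(t_2-t_1)\,I.$$
Thus $I=0$ when $t_2-t_1$ is smaller than a fixed constant. Backward iteration gives $P=\bar P$ on $[t_0,T]$. By (22), $\alpha_t=b(t,X_t,m_t)$, and this equation has only one solution. This proves (ii).

Any regular solution is the value function of this unique equilibrium. Two regular solutions therefore coincide on $[0,T]\times\mathbb T^d\times\mathcal P$. Together with Section 5, this proves (i). ∎

## 7. Closed-loop Nash equilibria: proof of (iii)

Constants $C$ are now independent of $N$. The driftless system has the uniformly elliptic generator
$$\mathcal L^N=\nu\sum_j\Delta_{x^j}+\tfrac12\sum_{j,l}q(x^j-x^l)\,D_{x^j}\cdot D_{x^l}.$$
For $\mathbf p=(p^1,\dots,p^N)$, let $A(\mathbf x,\mathbf p)$ solve
$$A^i=\hat\alpha(x^i,p^i,m_{\mathbf x}^N,\bar A^{-i}),\qquad 1\le i\le N.\tag{25}$$
The right side is a $\gamma$-contraction in the maximum norm. So $A$ is unique, and it is Lipschitz in $\mathbf p$ for that norm, uniformly in $N$. The Nash system is
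$$(\partial_t+\mathcal L^N)V^i+\sum_jA^j\cdot D_{x^j}V^i+L(x^i,A^i,m^N_{\mathbf x},\bar A^{-i})=0,\qquad V^i(T)=G(x^i,m^N_{\mathbf x}),\tag{26}$$
where $A$ is evaluated at $p^j=D_{x^j}V^j$.

### Step 1: an approximate solution

Put $U^i=U(t,x^i,m^N_{\mathbf x})$ and $b^i=b(t,x^i,m^N_{\mathbf x})$. The chain rule gives
$$D_{x^j}U^i=\mathbf 1_{i=j}D_xU+\frac1ND_mU(x^j),$$
$$\mathcal L^NU^i=\mathcal LU+\frac{2\nu}N\operatorname{div}_xD_mU(x^i)+\frac\nu{N^2}\sum_j\operatorname{tr}D^2_{mm}U(x^j,x^j).$$
Hence $\sum_j|D_{x^j}U^i|\le C$. By (5),
$$(\partial_t+\mathcal L^N)U^i+\sum_jb^j\cdot D_{x^j}U^i+L(x^i,b^i,m^N_{\mathbf x},Z)=\epsilon^i,\qquad |\epsilon^i|\le C/N.$$

### Step 2: a dimension-free gradient bound

Let $P_{t,r}$ be the transition operators of the system with drifts $b^j$. Since $\|m^N_{\mathbf x}-m^N_{\mathbf y}\|_E\le CN^{-1/2}|\mathbf x-\mathbf y|$, its drift and diffusion are Lipschitz in the Euclidean and Hilbert–Schmidt norms, uniformly in $N$. Its Jacobian flow $J$ therefore satisfies $\mathbb E|J_re|^2\le C|e|^2$.

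The Bismut–Elworthy–Li formula, applied with the idiosyncratic noises $\mathbf B$ only, reads
$$e\cdot DP_{t,r}\varphi=\frac1{\sqrt{2\nu}\,(r-t)}\,\mathbb E\Big[\varphi(\mathbf X_r)\int_t^r Je\cdot d\mathbf B\Big].$$
Hence, in the Euclidean norm of $\mathbb R^{dN}$,
$$|DP_{t,r}\varphi|\le C(r-t)^{-1/2}\|\varphi\|_\infty.\tag{27}$$

### Step 3: solving the Nash system

Write $V^i=U^i+w^i$. Then (26) becomes
$$\Big(\partial_t+\mathcal L^N+\sum_jb^j\cdot D_{x^j}\Big)w^i+F^i(t,\mathbf x,Dw)=0,\qquad w^i(T)=0,$$
where
$$F^i=\sum_j(A^j-b^j)\cdot(D_{x^j}U^i+D_{x^j}w^i)+L(x^i,A^i,m^N_{\mathbf x},\bar A^{-i})-L(x^i,b^i,m^N_{\mathbf x},Z)+\epsilon^i.$$

Let $\omega=\max_i|Dw^i|$. Since $Z=\frac1N\sum_jb^j$, the vector $(b^j)$ solves (25) up to an error $C(\omega+1/N)$. By contraction,
$$\max_j|A^j-b^j|\le C(\omega+1/N).\tag{28}$$
Also $\sum_j|D_{x^j}w^i|\le\sqrt N\,\omega$. Therefore
$$|F^i|\le C(\omega+1/N)\qquad\text{whenever }\omega\le N^{-1/2}.$$

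Inside $F$, replace each $Dw^i$ by its projection onto the ball of radius $N^{-1/2}$. The new nonlinearity is bounded and Lipschitz in $Dw$. Duhamel's formula and (27) give a solution by contraction. By linear parabolic regularity, it belongs to $W^{1,2}_p$ for every $p<\infty$.

For this solution, $\bar\omega(t)=\sup_{\mathbf x}\omega(t,\mathbf x)$ satisfies
$$\bar\omega(t)\le C\int_t^T(r-t)^{-1/2}\big(\bar\omega(r)+1/N\big)\,dr.$$
The singular Gronwall lemma gives $\bar\omega\le C/N$. Duhamel's formula then gives $|w^i|\le C/N$.

For large $N$ we have $C/N\le N^{-1/2}$. The projection is then inactive, and $V$ solves (26). Put $\alpha^{*i}=A^i$. With (28), this proves the first estimate in (iii).

If player $i$ deviates to $\alpha'$, the Itô–Krylov formula shows that $V^i(t,\mathbf X_t)$ has drift
$$(\alpha'-A^i)\cdot D_{x^i}V^i-L(X^i,A^i,m^N,\bar A^{-i})\ \ge\ -L(X^i,\alpha',m^N,\bar A^{-i}),$$
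with equality for $\alpha'=A^i$. So $\boldsymbol\alpha^*$ is a Nash equilibrium with values $V^i$.

### Step 4: uniqueness

Let $\boldsymbol\alpha$ be any closed-loop Nash equilibrium. Let $Y_t^i$ be the conditional remaining cost of player $i$ under $\mathbb P^{\boldsymbol\alpha}$. It is bounded. By martingale representation,
$$dY^i=-L(X^i,\alpha^i,m^N,\bar\alpha^{-i})\,dt+\sqrt{2\nu}\,p^i\cdot dB^{\boldsymbol\alpha,i}+d\mathcal M^i,$$
where $\mathcal M^i$ is an integral against the other Brownian motions.

Let $\alpha'=\hat\alpha(X^i,p^i,m^N,\bar\alpha^{-i})$ on $\{|p^i|\le n\}$, and $\alpha'=\alpha^i$ elsewhere. By Girsanov's theorem, this deviation changes the cost of player $i$ by
$$\mathbb E^{(\alpha',\boldsymbol\alpha^{-i})}\int_0^T\Big(L(X^i,\alpha',m^N,\bar\alpha^{-i})-L(X^i,\alpha^i,m^N,\bar\alpha^{-i})+p^i\cdot(\alpha'-\alpha^i)\Big)dt.$$
The integrand is nonpositive, and it is negative wherever $\alpha'\ne\alpha^i$. The Nash property therefore forces $\alpha'=\alpha^i$. As $n$ and $i$ are arbitrary, $\boldsymbol\alpha=A(\mathbf X,\mathbf p)$.

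Put $y^i=Y^i-V^i(t,\mathbf X_t)$ and $z^i=p^i-D_{x^i}V^i$. Then $y_T^i=0$ and $d\langle y^i\rangle\ge2\nu|z^i|^2dt$. Both profiles and $DV$ are bounded. So by (26), the drift of $y^i$ is at most
$$C'\max_j|\alpha^j-\alpha^{*j}|\le C''\max_j|z^j|$$
in absolute value. These constants may depend on $N$ and $\boldsymbol\alpha$. Itô's formula and Young's inequality give
$$\sum_i\mathbb E|y_t^i|^2+\nu\sum_i\mathbb E\int_t^T|z^i|^2\le C'''\int_t^T\sum_i\mathbb E|y^i|^2.$$
By Gronwall's lemma, $y=0$ and $z=0$. Hence $\boldsymbol\alpha=\boldsymbol\alpha^*$.

### Step 5: propagation of chaos

Work under $\mathbb P^{\boldsymbol\alpha^*}$. Given $W$, the $\delta_{\bar X_t^j}$ are i.i.d. bounded vectors in the Hilbert space $E$, with mean $m_t$. Therefore
$$\mathbb E\|m_t^N-m_t\|_E^2\le\frac CN+\frac CN\sum_j\mathbb E|X_t^j-\bar X_t^j|^2.$$
By Step 3, the drifts of $X^i$ and $\bar X^i$ differ by at most
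$$C\big(N^{-1}+|X^i-\bar X^i|+\|m^N-m\|_E\big).$$
The diffusion coefficients are Lipschitz by (2). BDG and Gronwall's lemma give the second estimate in (iii). This completes the proof of the theorem. ∎

## References

1. M. Li, C. Mou, Z. Wu, C. Zhou, *Linear-quadratic mean field games of controls with non-monotone data*, arXiv (2022).
2. P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions, *The Master Equation and the Convergence Problem in Mean Field Games*, Princeton (2019).
3. W. Gangbo, A. Mészáros, C. Mou, J. Zhang, Ann. Probab. (2022); C. Mou, J. Zhang, *Mean field game master equations with anti-monotonicity conditions* (2022); J. Jackson, A. Mészáros, *Quantitative convergence for displacement monotone mean field games of control* (2025).
4. R. Foguen Tchuendom, Dyn. Games Appl. (2018); F. Delarue, R. Foguen Tchuendom, Stochastic Process. Appl. (2020).
5. E. Bayraktar, A. Cecchin, A. Cohen, F. Delarue, J. Math. Pures Appl. (2021) and Math. Oper. Res. (2022).
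6. F. Delarue, *Restoring uniqueness to mean-field games by randomizing the equilibria*, Stoch. PDE Anal. Comput. (2019).
7. F. Delarue, Y. Ouknine, *Intrinsic regularization by noise for 1d mean field games*, arXiv (2024).
8. D. Lacker, Ann. Appl. Probab. (2020); D. Lacker, L. Le Flem, Ann. Appl. Probab. (2023); M. F. Djete, *Large population games with interactions through controls and common noise* (2021).
9. V. Marx, *Infinite-dimensional regularization of McKean–Vlasov equation with a Wasserstein diffusion*, Ann. Inst. H. Poincaré Probab. Stat. (2021).
10. M. Fuhrman, G. Tessitore, Ann. Probab. (2002).
11. W. E, J. Mattingly, Ya. Sinai, Comm. Math. Phys. (2001); S. Kuksin, A. Shirikyan, Comm. Math. Phys. (2000).
12. W. Liu, M. Röckner, *Stochastic Partial Differential Equations: An Introduction*, Chapter 4.
13. G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*.
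14. M. Taylor, *Partial Differential Equations III*, Chapters 13 and 16.
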